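\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fpb}{\overline{\mathbb{F}}_p}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rk}{rk}
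\DeclareMathOperator{\pr}{pr}

\title{The groups $\Sp_{2n}(\Fp)$ as regular Galois groups over $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq 3$ be an integer and $p\geq 5$ be a prime. We prove that the symplectic group $\Sp_{2n}(\Fp)$, including its centre, is the Galois group of a regular extension of $\Q(t)$, and hence a Galois group over every number field. No congruence condition is imposed on $p$, and the branch points lie in an explicit set that depends only on $n$. We also obtain the same result for $\Sp_{2n}(\Z_p)$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be a finite group. The inverse Galois problem asks for a Galois extension of $\Q$ with group $G$. Its regular form asks for a Galois extension of $\Q(t)$ with group $G$ in which $\Q$ is algebraically closed. In this paper we consider these questions for $G=\Sp_{2n}(\Fp)$, that is, we look for surjective representations
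\[
\rho:\operatorname{Gal}(\overline{\Q}/\Q)\longrightarrow \Sp_{2n}(\Fp).
\]
The usual source of symplectic representations is the $p$-torsion of abelian varieties, which realises the group of similitudes $\GSp_{2n}(\Fp)$, see for example \cite{Hall}. It cannot realise $\Sp_{2n}(\Fp)$ over $\Q$ for odd $p$, because Galois scales the Weil pairing by the cyclotomic character.

Most of the other known results concern the projective groups. Rigidity gives $\PSp_{2n}(\Fp)$ under congruence conditions on $p$ \cite{MM}. Thompson and V\"olklein \cite{TV} and Dettweiler and Reiter \cite{DR} treat symplectic groups whose rank is large compared with the size of the field. Automorphic methods give one of $\PSp_{2n}(\mathbb{F}_{p^d})$ and $\PGSp_{2n}(\mathbb{F}_{p^d})$ for fixed $p$ and infinitely many $d$ \cite{KLS}, or for fixed $d$ and a positive density of $p$ \cite{ADSW}. Zywina has removed all conditions on $p\geq 5$ for $\PSL_2(\Fp)$ \cite{ZywinaPSL2} and for several families of orthogonal groups, among them $\Omega_5(\Fp)\cong\PSp_4(\Fp)$ \cite{ZywinaOrth}.

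A realisation of $\PSp_{2n}(\Fp)$ need not lift to $\Sp_{2n}(\Fp)$, since the corresponding central embedding problem has an obstruction in the Brauer group (cf.~\cite[Chapter 9]{SerreTopics}). We are not aware of any $n$ for which the literature realises $\Sp_{2n}(\Fp)$ over $\Q$ for all large $p$. We do so here for every $n\geq 3$. To describe the branch points we need the following polynomials.

\begin{definition}\label{def_Bn}
For $n\geq 3$ we set $m=\lfloor (n-3)/2\rfloor$ and
\[
B_n(t)=(t^2+1)(t^2+c_n)\prod_{k=1}^{m}(t-k),\qquad
c_n=\begin{cases}4&\text{if } n\equiv 0,1 \pmod 4,\\ 2&\text{if } n\equiv 2,3\pmod 4.\end{cases}
\]
\end{definition}

\begin{theorem}[=Theorem \ref{thm_MainProof}]\label{thm_Main}
Let $n\geq 3$ and let $p\geq 5$ be a prime. There is a regular Galois extension of $\Q(t)$ with group $\Sp_{2n}(\Fp)$ which is unramified outside $\infty$ and the roots of $B_n(t)$.
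\end{theorem}

In Theorem \ref{thm_Zp} we prove the same statement for $\Sp_{2n}(\Z_p)$. Hilbert's irreducibility theorem gives the following consequence.

\begin{corollary}
Let $n\geq 3$ and let $p\geq 5$ be a prime. Every number field has infinitely many linearly disjoint Galois extensions with group $\Sp_{2n}(\Fp)$.
\end{corollary}

\begin{remark}
We prove nothing for $p\leq 3$ or for $n\leq 2$. For $n=1$ the problem is still being solved one prime at a time, see \cite{Karabiyik} for $p=13,19$. The following heuristic, which is not used in the sequel, suggests that $n\geq3$ is the natural range for a construction like ours. Our representations come from Hodge structures of weight two on which complex conjugation acts as a symplectic involution. This gives a nondegenerate alternating form on $H^{2,0}$, so $h^{2,0}$ is even. In rank at most $4$ either $h^{2,0}$ or $h^{1,1}$ then vanishes, and the Hodge structure cannot vary.
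\end{remark}

The starting point of the proof is that taking $H^1$ of a curve reverses the sign of a pairing and divides its multiplier by the cyclotomic character $\chi$. Zywina \cite{ZywinaOrth}, following Hall \cite{Hall}, applies this to quadratic twists of an elliptic curve and obtains orthogonal representations with trivial multiplier. We apply it to quadratic twists of an \emph{orthogonal} local system with multiplier $\chi$, and obtain symplectic representations with trivial multiplier. No embedding problem then has to be solved. The operation in question is Katz's middle convolution \cite{KatzRLS}, which was brought into inverse Galois theory in \cite{DR,Voelklein}. Its arithmetic form has been used, together with local systems of finite monodromy, to realise special linear groups \cite{Dettweiler,DR23}.

The difficulty is to find orthogonal local systems over $\Q$ that are ramified mildly enough for the convolution to have small rank. Ours are tensor products of two representations of rank two, one coming from an elliptic curve and one with dihedral image. The two factors are ramified at the same four finite points, all non-real, and half of the ramification cancels at each of them.

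The paper is arranged as follows. In \S\ref{sect_Prelim} we recall the convolution and prove the properties of its monodromy that we need. In \S\ref{sect_Groups} we give criteria for a subgroup of $\Sp_{2n}(\Fp)$ to be the whole group; the classification of maximal subgroups is needed only in dimensions $4$ and $6$. The two orthogonal local systems are constructed in \S\ref{sect_Systems}. Theorem \ref{thm_Main} is proved in \S\ref{sect_MainProof}, and its $p$-adic version in \S\ref{sect_Zp}.

\section{Preliminaries}\label{sect_Prelim}

Throughout the paper $p\geq 5$ is a prime, $\chi$ is the mod $p$ cyclotomic character, and $\omega\in\Fpb$ is a primitive cube root of unity.

\subsection{Local systems and monodromy tuples}

Let $S\subset\mathbb{A}^1_\Q$ be a finite closed set and $X=\mathbb{A}^1_\Q\setminus S$. We identify local systems on $X$ with continuous representations of $\pi_1(X)$. A local system is \textbf{orthogonal with multiplier $\nu$} if it carries a nondegenerate symmetric bilinear form which $\pi_1(X)$ scales by the character $\nu$. Its \textbf{geometric monodromy group} is the image of $\pi_1(X_{\overline{\Q}})$.

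Write $S(\C)=\{s_1,\dots,s_r\}$. A \textbf{standard basis} of $\pi_1(X(\C))$ consists of positively oriented simple loops $\alpha_k$ around $s_k$, meeting only at the base point, such that $\alpha_1\cdots\alpha_r$ is homotopic to a simple loop around all of $S(\C)$. Such a basis exists for every ordering of $S(\C)$, and a standard basis for a disc containing only $s_1,\dots,s_u$ can be extended to one for the plane. The images $(A_1,\dots,A_r)$ of a standard basis in a representation form a \textbf{monodromy tuple}. The product $A_1\cdots A_r$ is the inverse of the local monodromy at $\infty$.

We will use Kodaira's description of the local monodromy of an elliptic curve $E$ over a function field of characteristic $0$. On $E[p]$, a fibre of type $\mathrm{II}$ gives eigenvalues $-\omega,-\omega^2$, and a fibre of type $\mathrm{III}$ gives eigenvalues $\pm\sqrt{-1}$. If $p\nmid e$, a fibre of type $\mathrm{I}_e$ gives a nontrivial unipotent element, and a fibre of type $\mathrm{I}_e^*$ gives the negative of one. The fibre type is determined by the valuation of $j$ and the valuation of the discriminant modulo $12$ \cite[\S IV.9]{Silverman}.

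\subsection{Convolution of tuples}

The construction below is a form of the one in \cite{DR,Voelklein}. We include proofs in order to fix the conventions.

\begin{definition}\label{def_Conv}
Let $V$ be a finite-dimensional vector space over a field of characteristic different from $2$, and let $A_1,\dots,A_r\in\GL(V)$. Put $A=A_1\cdots A_r$, $V_k=(A_k-1)V$ and $T=V_1\oplus\dots\oplus V_r$, and let $e_k$ be the projection of $T$ onto its $k$-th summand. Define $\partial:T\to V$ and $M:T\to T$ by
\[
\partial v=\sum_{j=1}^r A_1\cdots A_{j-1}v_j,\qquad
(Mv)_j=(A_j-1)\Big(\sum_{k>j}v_k-\sum_{k<j}v_k\Big)-(A_j+1)v_j .
\]
The \textbf{convolution} of $(A_1,\dots,A_r)$ is the space $W=\{v\in T:\partial v\in(A+1)V\}$ together with the operators $h_k=1+Me_k$. Explicitly,
\begin{equation}\label{eq_h}
(h_kv)_j=\begin{cases} v_j+(A_j-1)v_k & \text{if } j<k,\\ -A_kv_k &\text{if } j=k,\\ v_j-(A_j-1)v_k &\text{if } j>k.\end{cases}
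\end{equation}
\end{definition}

\begin{lemma}\label{lemma_Conv}
Suppose that $\dim V\geq 2$ and that $\langle A_1,\dots,A_r\rangle$ is absolutely irreducible on $V$.
\begin{enumerate}
\item We have $W=M(T)$, so that $W$ is stable under the $h_k$, and
\[
\dim W=\sum_{k=1}^r\rk(A_k-1)-\dim\ker(A+1).
\]
\item The map $M$ restricts to an isomorphism $V_k\to(h_k-1)W$, under which $-A_k$ corresponds to $h_k$.
\item The group $\langle h_1,\dots,h_r\rangle$ is absolutely irreducible on $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the field is algebraically closed.

(1): For $v\in T$ and $0\leq j\leq r$ set $y_j=\sum_{k>j}v_k-\sum_{k\leq j}v_k$. Then $y_0=-y_r$ and $2v_j=y_{j-1}-y_j$, whence
\[
(Mv)_j=A_jy_j-y_{j-1},\qquad \partial Mv=Ay_r-y_0=(A+1)y_r .
\]
Thus $M(T)\subseteq W$. If $Mv=0$, then $y_r\in\ker(A+1)$, and $y_r$ determines all the $y_j$ and hence $v$. So $M(T)$ has codimension at most $\dim\ker(A+1)$ in $T$. On the other hand $A_1\cdots A_{j-1}v_j\equiv v_j$ modulo $V_1+\dots+V_{j-1}$, so the image of $\partial$ is $\sum_j V_j$. This is a nonzero invariant subspace of $V$, so $\partial$ is surjective, and $W$ has codimension exactly $\dim\ker(A+1)$.

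(2): A vector in the summand $V_k$ that is killed by $M$ is fixed by $A_j$ for $j\neq k$ and negated by $A_k$. By irreducibility it is zero. Next, $e_kW=e_kM(T)=(A_k-1)V'$, where
\[
V'=(A_k+1)V+\sum_{j\neq k}V_j\subseteq V .
\]
The subspace $V'$ is invariant, and it is nonzero because the $A_j$ are not all scalar. Hence $V'=V$, $e_kW=V_k$ and $(h_k-1)W=M(V_k)$. Finally, for $v\in V_k$ we have $h_kMv=M(v-(A_k+1)v)=M(-A_kv)$.

(3): Let $W'\subseteq W$ be a nonzero invariant subspace and let $V_k'=e_kW'\subseteq V_k$. Then $M(V'_k)=(h_k-1)W'\subseteq W'$. Taking components gives $(A_j-1)V_k'\subseteq V_j'$ for all $j,k$, including $j=k$. The sum of the $V_k'$ inside $V$ is therefore a nonzero invariant subspace, so it equals $V$. It follows that $V_j=(A_j-1)V\subseteq V_j'$ for all $j$, and so $W'\supseteq M(T)=W$.
\end{proof}

\subsection{Convolution of local systems}

\begin{proposition}[{cf.~\cite{KatzRLS,DW}}]\label{prop_MC}
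Let $\cV$ be an $\Fp$-local system on $X$ that is orthogonal with multiplier $\chi$. Let $(W;h_1,\dots,h_r)$ be the convolution of a monodromy tuple of $\cV$. There are a nondegenerate alternating form on $W$ and a continuous representation $\pi_1(X)\to\Sp(W)$ whose geometric monodromy group is $\langle h_1,\dots,h_r\rangle$.
\end{proposition}

\begin{proof}
Let $Y=\{(x,t)\in X\times X: x\neq t\}$, and let $q,\pi:Y\to X$ be the projections to $x$ and $t$ respectively. Let $\cK$ be the rank one $\Fp$-local system on $Y$ given by the quadratic character of $\sqrt{x-t}$. Set
\[
\cW=\operatorname{im}\big(R^1\pi_!(q^*\cV\otimes\cK)\longrightarrow R^1\pi_*(q^*\cV\otimes\cK)\big).
\]
The scheme $Y$ is the complement in $\mathbb{P}^1_X$ of a divisor that is finite \'etale over $X$, and we are in characteristic $0$. Hence both higher direct images are local systems and commute with base change \cite[\S4.7]{KatzSE}. As $\cK^{\otimes2}$ is trivial, $q^*\cV\otimes\cK$ has a perfect symmetric pairing with values in $\Fp(1)$. By Poincar\'e duality, cup product gives a perfect pairing
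\[
\cW\times\cW\longrightarrow R^2\pi_!\Fp(1)\cong\Fp ,
\]
and it is alternating because cup product is anticommutative in degree one. All these objects are defined over $\Q$, so the pairing is preserved by the whole of $\pi_1(X)$.

It remains to compute the geometric monodromy, which we do over $\C$. Let $t$ move inside a large disc containing $S(\C)$, and take a base point $x_0$ outside the disc. Extend the given standard basis to a standard basis $\alpha_1,\dots,\alpha_r,\beta$ of $\Pi=\pi_1(X(\C)\setminus\{t\},x_0)$. The group $\Pi$ acts on the stalk $V$ by $\alpha_k\mapsto A_k$ and $\beta\mapsto-1$. The stalk $\cW_t$ consists of the classes in $H^1(\Pi,V)$ whose restrictions to the cyclic groups generated by $\alpha_1,\dots,\alpha_r,\beta$ and $\alpha_1\cdots\alpha_r\beta$ vanish. Since $\beta-1$ acts invertibly, every class contains a unique cocycle $c$ with $c(\beta)=0$. In terms of $v_j=c(\alpha_j)$, the local conditions read $v_j\in V_j$ and $\partial v\in(A+1)V$. Thus $\cW_t=W$.

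The group $\pi_1(X(\C),t)$ is generated by $r$ pure braids. They act on $\Pi$ by Artin's automorphisms $\varphi_k$ \cite[\S1.4]{Birman}, which fix $\alpha_j$ for $j<k$ and satisfy
\[
\varphi_k(\beta)=\alpha_k\beta\alpha_k^{-1},\qquad
\varphi_k(\alpha_k)=(\alpha_k\beta)\alpha_k(\alpha_k\beta)^{-1},\qquad
\varphi_k(\alpha_j)=\gamma_k\alpha_j\gamma_k^{-1}\quad(j>k),
\]
where $\gamma_k=\alpha_k\beta\alpha_k^{-1}\beta^{-1}$. They act trivially on the coefficients $V$, as $t$ does not wind around $x_0$. The cocycle $c\circ\varphi_k$ takes the value $2v_k$ at $\beta$, the value $(1-2A_k)v_k$ at $\alpha_k$, and the value $v_j+2(1-A_j)v_k$ at $\alpha_j$ for $j>k$. Subtracting the coboundary $g\mapsto(1-g)v_k$ gives exactly \eqref{eq_h}.
\end{proof}

\section{Subgroups of \texorpdfstring{$\Sp_{2n}(\Fp)$}{finite symplectic groups}}\label{sect_Groups}

We call a linear automorphism $g\neq1$ \textbf{quadratic} if $(g-1)^2=0$. Over $\Fp$ such an element has order $p$.

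\subsection{Classification results}

We need three results from finite group theory. The case $d=4$ of the first goes back to Mitchell \cite{Mitchell}.

\begin{theorem}[{\cite[Tables 8.12, 8.13, 8.28 and 8.29]{BHR}}]\label{thm_BHR}
Let $d\in\{4,6\}$ and let $H$ be a maximal subgroup of $\Sp_d(\Fp)$. One of the following holds:
\begin{enumerate}
\item $H$ is reducible;
\item $H$ permutes the summands of a decomposition of $\Fpb^{\,d}$ into two or three subspaces of equal dimension;
\item $d=4$ and $H/\{\pm1\}$ is one of $2^4.\mathrm{A}_5$, $2^4.\mathrm{S}_5$ (with $\mathrm{A}_5$ acting faithfully on $2^4$), $\mathrm{A}_6$, $\mathrm{S}_6$, $\mathrm{A}_7$ and $\PSL_2(\Fp)$;
\item $d=6$ and $H=\Sp_2(\Fp)\otimes\mathrm{O}_3(\Fp)$;
\item $d=6$ and $H$ has an absolutely irreducible quasisimple normal subgroup $H_0$ of index dividing $4$. Moreover, if $H_0$ is of Lie type in characteristic $p$, then it is $\SL_2(\Fp)$ acting on the fifth symmetric power of its standard representation, with $p\geq7$.
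\end{enumerate}
\end{theorem}

\begin{theorem}[{Thompson \cite{Thompson}; see \cite{Chermak}}]\label{thm_Thompson}
Let $p\geq5$. If an irreducible quasisimple subgroup of $\GL_d(\Fp)$ contains a quadratic element, then it is of Lie type in characteristic $p$.
\end{theorem}

\begin{theorem}[{McLaughlin \cite{McLaughlin}}]\label{thm_McL}
Let $p$ be odd. An irreducible subgroup of $\Sp_{2n}(\Fp)$ that is generated by transvections is equal to $\Sp_{2n}(\Fp)$.
\end{theorem}

\subsection{Dimensions four and six}

\begin{lemma}\label{lemma_Sp4}
Let $G=\langle g_1,g_2\rangle\subseteq\Sp_4(\Fp)$ be absolutely irreducible. Suppose that $g_1$ and $g_2$ have nonzero trace and that the image of $g_1g_2$ in $\PSp_4(\Fp)$ has order $2p$. Then $G=\Sp_4(\Fp)$.
\end{lemma}

\begin{proof}
Suppose that $G$ lies in a maximal subgroup $H$. Case (1) of Theorem \ref{thm_BHR} is excluded by hypothesis. In case (2) there are two summands, and an element that exchanges them has trace zero. So $G$ would preserve both, contrary to absolute irreducibility.

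It remains to see that no group in case (3) has an element of order $2p$. This is clear for $\mathrm{A}_6$, $\mathrm{S}_6$, $\mathrm{A}_7$ and $\PSL_2(\Fp)$. For the other two groups we would need $p=5$. But a subgroup of order $5$ is its own centraliser in $\mathrm{S}_5$, and it has no nonzero fixed vector on $2^4$.
\end{proof}

\begin{lemma}\label{lemma_Sp6}
Let $G\subseteq\Sp_6(\Fp)$ be absolutely irreducible and generated by quadratic elements $g$ with $\rk(g-1)=2$. Then $G=\Sp_6(\Fp)$.
\end{lemma}

\begin{proof}
Suppose again that $G$ lies in a maximal subgroup $H$, necessarily irreducible. In case (2) of Theorem \ref{thm_BHR} the generators have order $p\geq5$, so they preserve every summand, which is impossible.

In case (4) an element of order $p$ has the form $g=u\otimes u'$ with $u$ and $u'$ unipotent. Filtering by an invariant flag in one factor shows that $\rk(g-1)$ is at least $3\rk(u-1)$ and at least $2\rk(u'-1)$. A nontrivial unipotent element $u'$ of $\mathrm{O}_3(\Fp)$ has $\rk(u'-1)=2$. Hence $\rk(g-1)\geq3$, a contradiction.

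In case (5) the generators lie in $H_0$. By Theorem \ref{thm_Thompson} we have $H_0=\SL_2(\Fp)$, acting on the fifth symmetric power. Its elements of order $p$ have a single Jordan block, so they are not quadratic.
\end{proof}

\subsection{Passing to higher dimension}

The next proposition allows us to determine the group generated by a convolution from an initial segment of the tuple.

\begin{proposition}\label{prop_Segment}
Let $(A_1,\dots,A_r)$ be a tuple acting on an $\Fp$-vector space $V$ of dimension at least $2$, with convolution $(W;h_1,\dots,h_r)$. Suppose that $G=\langle h_1,\dots,h_r\rangle$ preserves a nondegenerate alternating form on $W$. Let $u\leq r$ be such that $\langle A_1,\dots,A_u\rangle$ is absolutely irreducible, and let $(W';h_1',\dots,h_u')$ be the convolution of $(A_1,\dots,A_u)$.
\begin{enumerate}
\item The group $G'=\langle h_1',\dots,h_u'\rangle$ preserves a nondegenerate alternating form on $W'$.
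\item Suppose that $\dim W'\geq4$, that $G'=\Sp(W')$, and that each $h_k$ is quadratic or satisfies $\rk(h_k-1)\leq2$. Then $G=\Sp(W)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1): Let $\pr$ be the projection of $T$ onto $T'=V_1\oplus\dots\oplus V_u$. By Definition \ref{def_Conv} we have $\pr\circ h_k=h_k'\circ\pr$ for $k\leq u$, and $\pr\circ M|_{T'}$ is the map $M$ of the shorter tuple. Put
\[
W_0=M(T')=\sum_{k\leq u}(h_k-1)W .
\]
By Lemma \ref{lemma_Conv}(1) we have $\pr(W_0)=W'$. As the $h_k$ are symplectic, $W_0^\perp$ is the common fixed space of $h_1,\dots,h_u$, and by Lemma \ref{lemma_Conv}(2) this is $W\cap\ker(\pr)$. So $\pr$ identifies $W'$ with the symplectic space $W_0/R$, where $R=W_0\cap W_0^\perp$.

(2): We first find a symplectic subgroup inside $G$. The group $H=\langle h_1,\dots,h_u\rangle$ acts trivially on $R$ and on $W/W_0$, so the kernel $P$ of $H\to\Sp(W')$ is a $p$-group. Choose an involution $z\in H$ mapping to $-1$, and let $W_-$ and $W_+$ be its eigenspaces. They are nondegenerate and orthogonal, and $W_-\subseteq W_0$ maps isomorphically onto $W'$. The Frattini argument, applied to the Sylow subgroup $\langle z\rangle$ of the normal subgroup $P\langle z\rangle$, gives $H=P\,C_H(z)$. Thus $C_H(z)\subseteq\Sp(W_-)\times\Sp(W_+)$ projects onto the first factor, and its image in the second is a $p$-group. Since $\Sp(W_-)$ is perfect, the last term of the derived series of $C_H(z)$ is $\Sp(W_-)\times\{1\}$.

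Now let $\Sigma$ be the set of nonzero $v\in W$ such that $G$ contains the transvections with direction $v$. Join two elements of $\Sigma$ by an edge if they are not orthogonal. The connected components of this graph span mutually orthogonal subspaces, which $G$ permutes. Their sum is $W$ by Lemma \ref{lemma_Conv}(3), so they are nondegenerate and the sum is direct. The nonzero vectors of $W_-$ lie in a single component $\Sigma_0$, and its span $U$ has dimension at least $4$.

Suppose that $h_kU\neq U$. Then $h_k-1$ is injective on $U$, so it has rank at least $4$, and $h_k$ must be quadratic. As $h_k$ has order $p$, the summands $U$, $h_kU$ and $h_k^2U$ are distinct. But then $(h_k-1)^2$ is injective on $U$, a contradiction. Hence $U$ is $G$-stable, and $U=W$.

Finally, a nonzero subspace that is stable under all transvections in $G$ contains a vector not orthogonal to some $v\in\Sigma_0$. It therefore contains $v$, and by connectedness all of $\Sigma_0$. So the transvections in $G$ generate an irreducible subgroup, and Theorem \ref{thm_McL} applies.
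\end{proof}

\section{Two orthogonal local systems of rank four}\label{sect_Systems}

In this section $K=\Q(x)$. Both constructions involve two coprime, monic, irreducible quadratic polynomials $a,b\in\Q[x]$. We write $X_0$ for the complement of their roots in $\mathbb{A}^1_\Q$, and $\varepsilon$ for the quadratic character attached to $L=K(\sqrt a)$. A \textbf{reflection} is an element of $\GL_2$ with eigenvalues $1$ and $-1$.

\begin{lemma}\label{lemma_Tensor}
Let $\cF$ be a two-dimensional representation of $\pi_1(X_0)$ over $\Fpb$ with $\det\cF=\chi\varepsilon$, whose traces on $\ker\varepsilon$ lie in $\Fp$. Let $\cD$ be a two-dimensional representation over $\Fp$ with $\det\cD=\varepsilon$, whose image is a dihedral group of order $6$ or $8$ in its standard representation. Suppose that $\Gamma\subseteq\pi_1(X_0)$ is a subgroup that surjects onto this dihedral group and whose projective image under $\cF$ contains $\PSL_2(\Fp)$.

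Then $\cF\otimes\cD$ has a model $\cV$ over $\Fp$ that is orthogonal with multiplier $\chi$, and $\Gamma$ is absolutely irreducible on $\cV$.
\end{lemma}

\begin{proof}
The group $\Gamma_0=\Gamma\cap\ker\cD$ has solvable quotient in $\Gamma$, so its projective image still contains the perfect group $\PSL_2(\Fp)$. Hence the $\Gamma_0$-stable subspaces of $\cF\otimes\cD$ have the form $\cF\otimes D'$. As $\Gamma$ is absolutely irreducible on $\cD$, it is irreducible on $\cF\otimes\cD$.

If $\varepsilon(g)=-1$, then $\cD(g)$ is a reflection and has trace $0$. So all traces of $\cF\otimes\cD$ lie in $\Fp$. An irreducible representation of a finite group over $\Fpb$ is defined over its field of traces, which gives the model $\cV$. The product of the alternating forms on $\cF$ and $\cD$ is a symmetric form with multiplier $\chi\varepsilon^2=\chi$. The space of such forms is defined by linear equations over $\Fp$, so $\cV$ has a nonzero one, which is nondegenerate by irreducibility.
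\end{proof}

\subsection{The system with dihedral factor of order six}

\begin{proposition}\label{prop_Plus}
Let $a=x^2+1$ and $b=x^2+4$. There is an $\Fp$-local system $\cV_+$ of rank $4$ on $X_0$, orthogonal with multiplier $\chi$, with a monodromy tuple $(A_1,\dots,A_4)$ such that:
\begin{enumerate}
\item each $A_k$ is semisimple, with eigenvalues $(1,1,-1,-1)$ at the roots of $a$ and $(1,1,\omega,\omega^2)$ at the roots of $b$;
\item $A_1A_2A_3A_4$ is unipotent with two Jordan blocks of size $2$;
\item $A_1$ belongs to a root of $a$ and $A_2$ to a root of $b$, the group $\langle A_1,A_2\rangle$ is absolutely irreducible, and $A_1A_2$ has two Jordan blocks of size $2$, with eigenvalues $\sqrt{-1}$ and $-\sqrt{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the elliptic curve over $K$
\[
E:\ y^2=z^3-3ab\,z+2a^2b,\qquad \Delta=5184\,a^3b^2,\qquad j=576\,b .
\]
Its singular fibres are of type $\mathrm{III}$ at the roots of $a$, type $\mathrm{II}$ at the roots of $b$, and type $\mathrm{I}_2$ at $\infty$.

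The element $\theta=b(a+\sqrt a)$ of $L$ has norm $a(bx)^2$, so $L(\sqrt\theta)/K$ is cyclic of degree $4$. Let $\kappa$ be a faithful character of its Galois group with values in $\Fpb^\times$; then $\kappa^2=\varepsilon$. The function $\theta$ has simple zeros above the roots of $ab$, one double zero above $x=0$, and poles of order $4$ above $\infty$. Hence the local monodromy of $\kappa$ has order $4$ at the roots of $a$ and order $2$ at the roots of $b$, and it is trivial elsewhere. Put $\cF=E[p]\otimes\kappa$. It has determinant $\chi\varepsilon$, and its traces on $\ker\varepsilon$ lie in $\Fp$.

The cubic $z^3-9bz-18b$ has discriminant $54^2ab^2$ and is Eisenstein at $b$. It is unramified at $\infty$, since the substitution $z=xz'$ leads to the separable reduction $z'^3-9z'$. Its Galois group is thus $\mathrm{S}_3$, with inertia generated by transpositions at the roots of $a$ and by $3$-cycles at the roots of $b$. Let $\cD$ be the standard representation of this group, so that $\det\cD=\varepsilon$. The local monodromy is as follows.
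\begin{center}
\begin{tabular}{c|ccc}
 & roots of $a$ & roots of $b$ & $\infty$\\ \hline
$\cF$ & reflection & eigenvalues $\omega,\omega^2$ & nontrivial unipotent\\
$\cD$ & reflection & eigenvalues $\omega,\omega^2$ & trivial
\end{tabular}
\end{center}
This gives (1) and (2) for $\cF\otimes\cD$.

Choose a standard basis in which $\alpha_1$ and $\alpha_2$ lie in the upper half-plane and go around $i$ and $2i$ respectively. The function $j=576(x^2+4)$ maps the upper half-plane biholomorphically onto $\C\setminus[2304,\infty)$, sending $i$ to $1728$ and $2i$ to $0$. It therefore identifies $\Gamma=\langle\alpha_1,\alpha_2\rangle$ with the fundamental group of $\C\setminus\{0,1728\}$. The projective monodromy of $E$ is pulled back from the $j$-line, so $\Gamma$ surjects onto $\PSL_2(\Z)$, and $\alpha_1\alpha_2$ maps to a generator of the stabiliser of a cusp. Also $\cD(\Gamma)=\mathrm{S}_3$. Lemma \ref{lemma_Tensor} now provides $\cV_+$ and the irreducibility in (3).

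Finally, $\kappa(\alpha_1\alpha_2)$ has order $4$, so $\cF(\alpha_1\alpha_2)$ is $\pm\sqrt{-1}$ times a nontrivial unipotent element, while $\cD(\alpha_1\alpha_2)$ is a reflection. This gives the Jordan form of $A_1A_2$.
\end{proof}

\subsection{The system with dihedral factor of order eight}

To reach the remaining values of $n$, and in particular $n=3$, we need the opposite sign at infinity. We obtain it from an elliptic curve over $L$ that is isogenous to its conjugate, by extending its Galois representation as in the theory of $\Q$-curves \cite{Ribet}.

\begin{proposition}\label{prop_Minus}
Let $a=x^2+2$ and $b=x^2+1$. There is an $\Fp$-local system $\cV_-$ of rank $4$ on $X_0$, orthogonal with multiplier $\chi$, with a monodromy tuple $(A_1,\dots,A_4)$ such that:
\begin{enumerate}
\item each $A_k$ is semisimple with eigenvalues $(1,1,-1,-1)$;
\item $-A_1A_2A_3A_4$ is unipotent with two Jordan blocks of size $2$;
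\item the group $\langle A_1,\dots,A_4\rangle$ is absolutely irreducible.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta=x+\sqrt a$. The conjugate of $\eta$ over $K$ is $-2/\eta$, and
\[
L=\Q(\eta),\qquad x=\frac{\eta^2-2}{2\eta},\qquad b=\frac{\eta^4+4}{4\eta^2}.
\]
Consider the elliptic curve over $L$
\[
E:\ y^2=z^3-2b\eta\,z^2+bz,\qquad \Delta=16\,b^3\eta^4,\qquad j=\frac{256(1+\eta^4)^3}{\eta^4}.
\]
It has fibres of type $\mathrm{III}$ at the four zeros of $b$. At $\eta=0$ the valuations of $j$ and $\Delta$ are $-4$ and $-2$, and at $\eta=\infty$ they are $-8$ and $-10$. So the fibres at these two places, which are the places above $x=\infty$, have types $\mathrm{I}_4^*$ and $\mathrm{I}_8^*$. Elsewhere $E$ has good reduction, in particular above the roots of $a$.

The map $X_0(2)\to X(1)$ is given by $j=(s+16)^3/s$ in a suitable coordinate $s$, and our $j$-invariant is obtained from the cyclic cover $s=16\eta^4$. As $\Gamma_0(2)$ surjects onto the perfect group $\PSL_2(\Fp)$, the projective geometric monodromy group of $E[p]$ is $\PSL_2(\Fp)$.

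The quotient of $E$ by the point $(0,0)$ of order $2$ is $y^2=z^3+4b\eta z^2+b\eta^4z$. The substitution $(z,y)\mapsto(\eta^2z,\eta^3y)$ turns it into $y^2=z^3+(4b/\eta)z^2+bz$, which is the conjugate of $E$ over $K$. The irreducible representation $E[p]\otimes\Fpb$ of $\operatorname{Gal}(\overline K/L)$ is therefore isomorphic to its conjugate, and so it extends to a representation $\cF$ of $\operatorname{Gal}(\overline K/K)$. Away from the roots of $a$ the inertia groups lie in $\operatorname{Gal}(\overline K/L)$. Hence $\cF$ is unramified on $X_0$, and its local monodromy at $\infty$ and at the roots of $b$ is that of $E[p]$.

By the Weil pairing, $\det\cF$ is $\chi$ or $\chi\varepsilon$. The local monodromy at a root of $a$ has square $1$, because $E$ has good reduction above it. If $\det\cF=\chi$, this monodromy has determinant $1$ and is therefore scalar. The projective geometric monodromy group would then be generated by the two involutions at the roots of $b$, which is impossible since it contains $\PSL_2(\Fp)$. So $\det\cF=\chi\varepsilon$, and the local monodromy at the roots of $a$ is a reflection.

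For the dihedral factor we use the quartic $z^4-4bz^2+2ab$. Its roots are $\pm z_1,\pm z_2$, where
\[
z_1^2=2b+x\sqrt{2b},\qquad z_2^2=2b-x\sqrt{2b},\qquad (z_1z_2)^2=2ab .
\]
Let $\cD$ be the representation by signed permutation matrices given by the Galois action on $(z_1,z_2)$. Its determinant is the product of the quadratic characters of $\sqrt{2b}$ and $\sqrt{2ab}$, which is $\varepsilon$. The formulas above show that $\cD$ is unramified on $X_0$. It is also unramified at $\infty$, where $z=xz'$ leads to the separable reduction $z'^4-4z'^2+2$. At a root of $b$ the quartic is Eisenstein, so inertia acts by a rotation of order $4$. At a root of $a$ one of $z_1^2,z_2^2$ has a simple zero and the other is a unit, so inertia acts by a reflection. Thus the geometric monodromy group of $\cD$ is dihedral of order $8$, and we have the following table.
\begin{center}
\begin{tabular}{c|ccc}
 & roots of $a$ & roots of $b$ & $\infty$\\ \hline
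$\cF$ & reflection & eigenvalues $\pm\sqrt{-1}$ & $-$(nontrivial unipotent)\\
$\cD$ & reflection & eigenvalues $\pm\sqrt{-1}$ & trivial
\end{tabular}
\end{center}
The proposition follows from this table and Lemma \ref{lemma_Tensor}, applied with $\Gamma=\pi_1(X_0(\C))$.
\end{proof}

\section{Proof of Main Theorem}\label{sect_MainProof}

We now twist $\cV_+$ and $\cV_-$ by quadratic characters, so that their convolutions run through all even ranks from $6$ onwards.

\begin{theorem}[=Theorem \ref{thm_Main}]\label{thm_MainProof}
Let $n\geq3$, let $p\geq5$ be a prime, and let $X$ be the complement in $\mathbb{A}^1_\Q$ of the roots of $B_n$. There is a continuous representation $\rho:\pi_1(X)\to\Sp_{2n}(\Fp)$ whose geometric monodromy group is $\Sp_{2n}(\Fp)$. Its kernel cuts out a regular extension of $\Q(t)$ with this Galois group, unramified on $X$.
\end{theorem}

\begin{proof}
Let $m=\lfloor(n-3)/2\rfloor$. Start from $\cV_+$ if $n\equiv0,1\pmod4$ and from $\cV_-$ if $n\equiv2,3\pmod 4$, and let $\cV$ be its twist by the quadratic character of $\sqrt{(x-1)\cdots(x-m)}$. Then $\cV$ is a local system on $X$, and it is still orthogonal with multiplier $\chi$. It has a monodromy tuple
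\[
(A_1,A_2,A_3,A_4,\underbrace{-1,\dots,-1}_{m}),
\]
where $A_1,\dots,A_4$ are as in Proposition \ref{prop_Plus} or \ref{prop_Minus}. Let $(W;h_1,\dots,h_{m+4})$ be the convolution of this tuple. Proposition \ref{prop_MC} gives a representation $\rho:\pi_1(X)\to\Sp(W)$ with geometric monodromy group $G=\langle h_1,\dots,h_{m+4}\rangle$.

We first compute the dimension of $W$. The product $A$ of the tuple is $\delta$ times a unipotent element with two Jordan blocks of size $2$, where $\delta=(-1)^m$ for $\cV_+$ and $\delta=(-1)^{m+1}$ for $\cV_-$. By Lemma \ref{lemma_Conv}(1), $\dim W$ is $4m+8$ if $\delta=1$ and $4m+6$ if $\delta=-1$. The following table shows that $\dim W=2n$ in every case.
\begin{center}
\begin{tabular}{c|c|c|c|c}
$n\bmod4$ & System & $m$ & Parity of $m$ & $\delta$\\ \hline
$0$ & $\cV_+$ & $(n-4)/2$ & even & $+1$\\
$1$ & $\cV_+$ & $(n-3)/2$ & odd & $-1$\\
$2$ & $\cV_-$ & $(n-4)/2$ & odd & $+1$\\
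$3$ & $\cV_-$ & $(n-3)/2$ & even & $-1$
\end{tabular}
\end{center}

By Lemma \ref{lemma_Conv}(2) we have $\rk(h_k-1)=2$ for $k\leq4$. For $k>4$ the operator $h_k$ acts trivially on $(h_k-1)W$, so it is quadratic. To deduce $G=\Sp(W)$ from Proposition \ref{prop_Segment}, it remains to choose $u$ so that $\dim W'\geq4$ and $G'=\Sp(W')$.

For $\cV_+$ we take $u=2$. By Proposition \ref{prop_Plus}(3) and Lemma \ref{lemma_Conv}, the space $W'=V_1\oplus V_2$ has dimension $4$ and $G'$ is absolutely irreducible. The element $h_1'$ is unipotent and $h_2'$ has eigenvalues $(1,1,-\omega,-\omega^2)$, so their traces are $4$ and $3$, both nonzero. By \eqref{eq_h}, if $w=v_1+(A_1-1)v_2$, then
\[
h_1'h_2'(v_1,v_2)=\big(-A_1w,\ -A_2v_2-(A_2-1)w\big).
\]
Hence the map $\partial(v_1,v_2)=v_1+A_1v_2$ satisfies $\partial\circ h_1'h_2'=-A_1A_2\circ\partial$. We saw in the proof of Lemma \ref{lemma_Conv} that $\partial$ is surjective, so here it is an isomorphism. Thus $h_1'h_2'$ has two Jordan blocks of size $2$ with eigenvalues $\pm\sqrt{-1}$, and its image in $\PSp(W')$ has order $2p$. Lemma \ref{lemma_Sp4} gives $G'=\Sp(W')$.

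For $\cV_-$ we take $u=4$. By Proposition \ref{prop_Minus} and Lemma \ref{lemma_Conv}, the space $W'$ has dimension $8-2=6$, the group $G'$ is absolutely irreducible, and each $h_k'$ is quadratic with $\rk(h_k'-1)=2$. Lemma \ref{lemma_Sp6} gives $G'=\Sp(W')$.

In both cases $G=\Sp(W)$. The groups $\pi_1(X)$ and $\pi_1(X_{\overline\Q})$ therefore have the same image under $\rho$, which means that the extension cut out by $\rho$ is regular.
\end{proof}

\section{The groups \texorpdfstring{$\Sp_{2n}(\Z_p)$}{Sp(2n,Zp)}}\label{sect_Zp}

\begin{theorem}\label{thm_Zp}
Let $n$, $p$ and $X$ be as in Theorem \ref{thm_MainProof}. There is a continuous representation $\pi_1(X)\to\Sp_{2n}(\Z_p)$ whose geometric monodromy group is $\Sp_{2n}(\Z_p)$. In particular, $\Sp_{2n}(\Z/p^e\Z)$ is the Galois group of a regular extension of $\Q(t)$ for every $e\geq1$.
\end{theorem}

\begin{proof}
Carry out the constructions of \S\ref{sect_Systems} with the Tate module $T_pE$ in place of $E[p]$, over the ring of integers of a sufficiently large finite extension of $\Q_p$. The two tables of local monodromy are unchanged. The representation $\cF\otimes\cD$ has traces in $\Z_p$ and is residually absolutely irreducible, so it has a model over $\Z_p$ \cite{Carayol}. After the same quadratic twist we obtain a $\Z_p$-local system whose reduction is a system $\cV$ as in \S\ref{sect_MainProof}. Over $\Q_p$ it is orthogonal, with multiplier the $p$-adic cyclotomic character.

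Apply Definition \ref{def_Conv} to its monodromy tuple over $\Z_p$, and call the resulting module $\Lambda$. The operators $A_k-1$ and $A+1$ have the same ranks over $\Q_p$ as modulo $p$, so their images are direct summands. The map $\partial$ is surjective by Nakayama's lemma. Hence $\Lambda$ is free and $\Lambda/p\Lambda=W$, compatibly with the operators $h_k$.

The proof of Proposition \ref{prop_MC} applies with coefficients in $\Q_p$. It gives a representation $\pi_1(X)\to\Sp(\Lambda\otimes\Q_p)$ whose geometric monodromy group $G$ is the closure of $\langle h_1,\dots,h_{m+4}\rangle$. Since $W$ is irreducible, the only $G$-stable lattices are the $p^e\Lambda$ with $e\in\Z$. The group $\pi_1(X)$ permutes these lattices and acts with determinant $1$, so it preserves $\Lambda$. The dual lattice of $\Lambda$ is also $G$-stable, so after scaling the form we may assume that $\Lambda$ is self-dual.

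We have thus obtained a representation into $\Sp_{2n}(\Z_p)$, and by \S\ref{sect_MainProof} the group $G$ surjects onto $\Sp_{2n}(\Fp)$. For $p\geq5$, a closed subgroup of $\Sp_{2n}(\Z_p)$ with this property is the whole group \cite[Lemme 1]{SerreVigneras}.
\end{proof}

\end{document}
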